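\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=22mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathcal{H}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Decomposition into independent transversals:\\ the strong coloring conjecture up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a multipartite graph with maximum degree $\Delta$ and any number of parts, each of size $n$. The strong coloring conjecture predicts that $V(G)$ can be decomposed into independent transversals whenever $n\ge 2\Delta$. Haxell proved that $n\ge (11/4+o(1))\Delta$ is enough. We prove the conjecture up to an additive constant: $n\ge 2\Delta+C$ is enough, where $C$ is absolute. In fact, it suffices that $d(u)+d(v)\le n-C$ for every edge $uv$. As applications, we obtain proper colorings that are equitable on every part of a given partition, and we determine the minimum degree forcing a perfect $K_k$-packing in a balanced $k$-partite graph up to a constant independent of $k$.
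\end{abstract}

\section{Introduction}

\subsection{State of the art}

Let $G$ be a multipartite graph with parts $V_1,\ldots,V_k$. An \emph{independent transversal} is a set of $k$ pairwise nonadjacent vertices, one in each part. Settling a conjecture of Bollob\'as, Erd\H{o}s, and Szemer\'edi~\cite{BES75}, Haxell determined how large the parts must be to force one.

\begin{theorem}[Haxell~\cite{H01}]\label{thm:haxell}
A multipartite graph with maximum degree $\Delta\ge1$ and parts of size at least $2\Delta$ has an independent transversal.
\end{theorem}

Szab\'o and Tardos~\cite{ST06} showed that $2\Delta$ cannot be replaced by $2\Delta-1$.

When all parts have the same size $n$, one can ask for $n$ pairwise disjoint independent transversals, which then decompose the vertex set. This question goes back to Alon~\cite{A88} and Fellows~\cite{F90}. Given a graph $G$, add fewer than $n$ isolated vertices to make its order divisible by $n$. We call $G$ \emph{strongly $n$-colorable} if, for every partition of the resulting vertex set into parts of size $n$, some proper $n$-coloring uses each color once on each part. The least such $n$ is the \emph{strong chromatic number} $s\chi(G)$. Edges inside a part are irrelevant here, so this is exactly the decomposition problem for multipartite graphs. The central conjecture, stated explicitly by Aharoni, Berger, and Ziv~\cite{ABZ07}, is that the hypothesis of Theorem~\ref{thm:haxell} already guarantees a decomposition.

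\begin{conjecture}[Strong coloring conjecture]\label{con:strong}
Every graph $G$ with maximum degree $\Delta\ge1$ satisfies $s\chi(G)\le2\Delta$.
\end{conjecture}

Alon~\cite{A92} proved that $s\chi(G)=O(\Delta)$. Haxell obtained the bound $3\Delta-1$ in~\cite{H04} and the bound $(11/4+o(1))\Delta$ in~\cite{H08}. To our knowledge, these are the best general bounds in the literature. The fractional relaxation of Conjecture~\ref{con:strong} was proved in~\cite{ABZ07}. More is known when the number of parts is bounded. The conjecture holds if $\Delta\ge|V(G)|/6$, by work of Axenovich and Martin~\cite{AM06} and of Johansson, Johansson, and Markstr\"om~\cite{JJM10}. Lo and Sanhueza-Matamala~\cite{LS19} proved that $s\chi(G)\le(2+o(1))\Delta$ if $\Delta=\Omega(|V(G)|)$.

Another line of work allows arbitrarily many parts but restricts the \emph{local degree}, the largest number of neighbors that a vertex has in a single part. For local degree $o(\Delta)$, Loh and Sudakov~\cite{LS07} found a decomposition when $n\ge(2+o(1))\Delta$, and conjectured that $n\ge(1+o(1))\Delta$ suffices. Under the latter condition, Chakraborti and Tran~\cite{CT24} found $(1-o(1))n$ disjoint independent transversals, and Zhang~\cite{Z26} recently obtained the full decomposition. All three results rely on the local degree being small.

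\subsection{Main result}

We prove Conjecture~\ref{con:strong} up to an additive constant, with no restriction on the local degree or on the number of parts. Our argument only needs a bound on the \emph{Ore-degree} $\theta(G)$, the maximum of $d(u)+d(v)$ over all edges $uv$. We set $\theta(G)=0$ if $G$ has no edges.

\begin{theorem}[Decomposition into independent transversals]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a multipartite graph with parts $V_1,\ldots,V_k$ of size $n\ge\theta(G)+C$. Then $V(G)$ can be decomposed into $n$ independent transversals. In particular, every graph $G$ satisfies
\[
s\chi(G)\le\theta(G)+C\le2\Delta(G)+C.
\]
\end{theorem}

For all sufficiently large $n$, the proof allows $C=10^9$; we have not tried to optimize this number. Apart from the value of $C$, the theorem is sharp for every ratio between the degrees of adjacent vertices. Indeed, let $a,b\ge1$ with $a+b=n+1$, and let the only edges of $G$ form a copy of $K_{a,b}$ between $V_1$ and $V_2$. Then $\theta(G)=n+1$. No independent transversal contains two of the $n+1$ vertices of this copy, so there is no decomposition.

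Our first application concerns equitable colorings. Kierstead and Kostochka~\cite{KK08} proved that if $\theta(G)\le 2n-1$, then $G$ has a proper $n$-coloring whose color classes differ in size by at most one. With about twice as many colors, we can achieve this on all parts of an arbitrary partition at once. The example above shows that at least $\theta(G)$ colors may be needed.

\begin{corollary}\label{cor:equitable}
Let $G$ be a graph, let $X_1,\ldots,X_m$ be a partition of $V(G)$, and let $n\ge\theta(G)+C$. Then $G$ has a proper $n$-coloring in which every color appears $\lfloor|X_i|/n\rfloor$ or $\lceil|X_i|/n\rceil$ times on $X_i$, for each $i$.
\end{corollary}

\begin{proof}
Cut each $X_i$ into sets of size $n$ and at most one smaller set. Fill up the smaller sets with new isolated vertices, discard the edges inside each set, and apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Perfect clique packings in multipartite graphs}

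A \emph{perfect $K_k$-packing} is a partition of the vertex set into cliques of order $k$. Lo and Sanhueza-Matamala~\cite{LS19} showed that a $k$-partite graph with parts of size $n$ and minimum degree at least $(k-3/2+\varepsilon)n$ has one, provided that $n$ is large in terms of $k$ and $\varepsilon$. We replace $\varepsilon n$ by an absolute constant and drop the condition on $n$.

\begin{theorem}\label{thm:cliques}
Let $k\ge2$ and $n\ge1$. Every $k$-partite graph with parts of size $n$ and minimum degree at least $(k-3/2)n+C/2$ has a perfect $K_k$-packing.
\end{theorem}

\begin{proof}
The nonadjacent pairs of vertices in distinct parts form a multipartite graph with maximum degree at most $(n-C)/2$. Theorem~\ref{thm:main} decomposes it into independent transversals, and these are cliques of the original graph.
\end{proof}

Taking $|a-b|\le1$ in the example above and passing to the multipartite complement shows that minimum degree at least $(k-3/2)n-1$ is not enough.

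\subsection{Proof strategy}

A familiar step in this area is to split every part into pieces and to treat the resulting smaller multipartite graphs separately; see~\cite{A92,CT24,LS07}. We split just once, into three graphs whose part sizes are each one less than a prime. Vinogradov's three primes theorem provides such sizes, and for them the problem can be solved algebraically.

The difficulty is the cost of the splitting. A random split perturbs the degrees by at least about $\sqrt n$, whereas we can only afford a constant. We therefore do not try to preserve the maximum degree, and work with a more forgiving parameter. Call a graph \emph{$m$-Ore-degenerate} if its edges can be deleted one at a time so that each edge $uv$ satisfies $d(u)+d(v)\le m$ in the graph that remains just before its deletion. This weaker condition is all that the algebraic step needs.

\begin{theorem}\label{thm:prime}
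Let $p$ be an odd prime, and let $G$ be a $(p-1)$-Ore-degenerate multipartite graph with parts of size $p-1$. Then $V(G)$ can be decomposed into $p-1$ independent transversals.
\end{theorem}

The main point of the paper is that, for this parameter, splitting costs only a constant.

\begin{theorem}\label{thm:split}
Let $n=n_1+n_2+n_3$, where each $n_j$ is an integer with $n_j\ge n/4$. Let $G$ be a multipartite graph with parts $V_1,\ldots,V_k$ of size $n\ge\theta(G)+8\cdot10^8$. Then there is a partition $V(G)=U_1\cup U_2\cup U_3$ such that, for each $j\in[3]$, the graph $G[U_j]$ is $n_j$-Ore-degenerate and $|U_j\cap V_i|=n_j$ for all $i\in[k]$.
\end{theorem}

Here is why this is possible. We fix an order for deleting the edges of $G$ in advance and use it in all three subgraphs. Suppose that $s$ edges meeting $uv$ are deleted before $uv$. Then the degree sum of $uv$ has dropped by $s$, so the remaining neighborhoods of $u$ and $v$ only need to be split proportionally up to an error of order $s$. Using maximum cardinality search, we find an order in which every vertex belongs to only $O(s)$ of the neighborhoods that require accuracy $s$. Give such a constraint weight $1/s$, and let $s$ range over the powers of two. The squares of the weights at any one vertex then add up to $O(\sum_s s\cdot s^{-2})=O(1)$. The recently proved Koml\'os conjecture now lets us meet all the constraints at once, however large the graph is.

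\medskip
\noindent{\bf Organization.} Section~\ref{sec:tools} contains the two external results that we use, together with a rounding lemma. Theorem~\ref{thm:split} is proved in the next three sections: Section~\ref{sec:frame} reduces it to four properties, Section~\ref{sec:algorithm} constructs the deletion order, and Section~\ref{sec:analysis} verifies the properties. We prove Theorem~\ref{thm:prime} in Section~\ref{sec:prime} and Theorem~\ref{thm:main} in Section~\ref{sec:reduction}. Section~\ref{sec:remarks} discusses what remains open.

\medskip
\noindent{\bf Notation.} All graphs are finite and simple, and $[n]=\{1,\ldots,n\}$. We write $N_G(v)$ and $d_G(v)$ for the neighborhood and the degree of $v$, dropping the subscript when no confusion can arise, and $G[U]$ for the subgraph induced by $U$. The Euclidean and maximum norms are denoted by $\|\cdot\|_2$ and $\|\cdot\|_\infty$.

\section{Tools from number theory and discrepancy}\label{sec:tools}

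We need the three primes theorem with summands of comparable size. Results of this type go back to Haselgrove~\cite{H51}. The following is a special case of a theorem of Matom\"aki, Maynard, and Shao.

\begin{theorem}[Vinogradov's theorem with almost equal summands, see~\cite{MMS17}]\label{thm:vinogradov}
Every sufficiently large odd integer $m$ is a sum of three primes $p_1,p_2,p_3$ with $|p_j-m/3|\le m^{2/3}$ for each $j\in[3]$.
\end{theorem}

The Koml\'os conjecture was proved by Guo, Fang, and Lu~\cite{GFL26}, with constant $3\sqrt{2\pi}$. We quote the weaker constant from the elementary proof of Karingula and Lovett~\cite{KL26}.

\begin{theorem}[Guo--Fang--Lu~\cite{GFL26}, Karingula--Lovett~\cite{KL26}]\label{thm:komlos}
For any vectors $z_1,\ldots,z_m\in\R^d$ of Euclidean norm at most $1$, there are signs $\varepsilon_1,\ldots,\varepsilon_m\in\{-1,1\}$ such that $\|\sum_i\varepsilon_iz_i\|_\infty\le36$.
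\end{theorem}

We deduce a version with three classes and exact sizes in every part. The proof combines the binary rounding of Lov\'asz, Spencer, and Vesztergombi~\cite{LSV86} with the pairing of vertices inside parts used in~\cite{A92,CT24,LS07}.

\begin{lemma}\label{lem:round}
Let $n=n_1+n_2+n_3$, where the $n_j$ are positive integers, and let $V$ be a disjoint union of sets $V_1,\ldots,V_k$ of size $n$. For each $w\in V$, let $z_w\in\R^d$ satisfy $\|z_w\|_2\le1$, and write $z(U)=\sum_{w\in U}z_w$. Then there is a partition $V=U_1\cup U_2\cup U_3$ such that, for all $i\in[k]$ and $j\in[3]$,
\[
|U_j\cap V_i|=n_j\qquad\text{and}\qquad\Big\|z(U_j)-\frac{n_j}{n}\,z(V)\Big\|_\infty\le144.
\]
\end{lemma}

\begin{proof}
We first show that, for any common part size $n$ and any integer $0\le m\le n$, some $U\subseteq V$ satisfies
\begin{equation}\label{eq:two}
|U\cap V_i|=m\ \text{ for all }i\in[k]\qquad\text{and}\qquad\Big\|z(U)-\frac mn\,z(V)\Big\|_\infty\le72.
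\end{equation}
Call $x\in[0,1]^V$ \emph{$t$-feasible} if $2^tx$ is an integer vector and $\sum_{w\in V_i}x_w=m$ for every $i$. Suppose that $x$ is $t$-feasible with $t\ge1$. As $2^tm$ is even, each $V_i$ has an even number of elements $w$ for which $2^tx_w$ is odd. Arrange these elements into disjoint ordered pairs $(w,w')$ within each $V_i$, and apply Theorem~\ref{thm:komlos} to the vectors $(z_w-z_{w'})/2$ of all the pairs together. If $(w,w')$ receives the sign $\varepsilon$, add $\varepsilon2^{-t}$ to $x_w$ and subtract it from $x_{w'}$. The new vector is $(t-1)$-feasible, and $\sum_wx_wz_w$ has moved by at most $72\cdot2^{-t}$ in the maximum norm.

For any $T\ge1$, rounding $m/n$ suitably up or down in each coordinate gives a $T$-feasible vector with $|x_w-m/n|\le2^{-T}$ for all $w$. After $T$ of the above steps, we reach the indicator vector of a set that satisfies~\eqref{eq:two} with $72+2^{-T}|V|$ in place of $72$. Since $T$ is arbitrary and $V$ has finitely many subsets, \eqref{eq:two} follows.

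Now obtain $U_1$ from~\eqref{eq:two} with $m=n_1$. Obtain $U_2$ by applying~\eqref{eq:two} to $V\setminus U_1$, whose parts have size $n_2+n_3$, with $m=n_2$. Let $U_3$ consist of the remaining elements. Denote the two error vectors by $E_1$ and $E_2$, and put $\beta=n_2/(n_2+n_3)$. For $j=1,2,3$, the vector $z(U_j)-\frac{n_j}nz(V)$ equals $E_1$, $E_2-\beta E_1$, and $-E_2-(1-\beta)E_1$, respectively. Each has maximum norm at most $144$.
\end{proof}

\section{Frame of the proof}\label{sec:frame}

In this section and the next two, $G$ and $n_1,n_2,n_3$ are as in Theorem~\ref{thm:split}. Put
\[
\alpha_j=\frac{n_j}{n}\ge\frac14,\qquad L=5\cdot10^7,\qquad\mH=\{L,2L,4L,\ldots,2^nL\}.
\]
With this notation, our hypothesis reads $\theta(G)\le n-16L$.

A \emph{deletion order} is a linear order on $E(G)$, which we think of as a schedule for deleting the edges. Given such an order, the \emph{slack} $s(e)$ of an edge $e$ is the number of edges that share an endpoint with $e$ and are deleted before it. We will construct a deletion order, together with a number $r_w(v)$ for every vertex $w$ and every $v\in N(w)$, such that the following hold.
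\begin{enumerate}[leftmargin=*,label={\bfseries\emph{A\arabic*}}]
\item\label{A1} For every vertex $w$, the numbers $r_w(v)$ with $v\in N(w)$ are distinct positive integers.
\item\label{A2} If $v$ is an endpoint of an edge $e$, and $vw$ is an edge that is not deleted before $e$, then $r_w(v)\le s(e)+2$.
\end{enumerate}
In~\ref{A2}, the case $vw=e$ is allowed.

For a vertex $v$ and an integer $a\ge0$, let $N^{a}(v)$ be the set of $w\in N(v)$ such that $vw$ is not among the first $a$ edges at $v$ in the deletion order. This set is empty if $a\ge d(v)$. For $v\in V(G)$, $h\in\mH$, and $\ell\in\{0,1,\ldots,32\}$, define the \emph{test set}
\[
R(v,h,\ell)=\{w\in N^{\ell h}(v):r_w(v)\le32h\}.
\]
We will find a partition $V(G)=U_1\cup U_2\cup U_3$ with the following properties for each $j\in[3]$.
\begin{enumerate}[leftmargin=*,label={\bfseries\emph{B\arabic*}}]
\item\label{B1} For every $i\in[k]$, we have $|U_j\cap V_i|=n_j$.
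\item\label{B2} For every triple $(v,h,\ell)$ as above, we have $|U_j\cap R(v,h,\ell)|\le\alpha_j|R(v,h,\ell)|+h$.
\end{enumerate}

We first check that these properties imply Theorem~\ref{thm:split}. In view of~\ref{B1}, only the following remains to be shown.

\begin{lemma}\label{lem:frame}
If \ref{A2} and \ref{B2} hold, then $G[U_j]$ is $n_j$-Ore-degenerate for each $j\in[3]$.
\end{lemma}

\begin{proof}
Delete the edges of $G[U_j]$ in the order inherited from $G$. Fix one of them, say $e=uv$. Let $a_u$ and $a_v$ be the numbers of edges of $G$ at $u$ and at $v$ that are deleted before $e$, so that $s(e)=a_u+a_v$. Just before $e$ is deleted from $G[U_j]$, the degrees of its endpoints add up to
\[
S=|U_j\cap N^{a_u}(u)|+|U_j\cap N^{a_v}(v)|.
\]
We must show that $S\le n_j$.

Let $h$ be the least element of $\mH$ with $s(e)+2\le32h$; it exists because $s(e)+2\le\theta(G)\le n$. By minimality, either $h=L$ or $16h<s(e)+2$. In both cases,
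\begin{equation}\label{eq:h}
16h\le16L+s(e).
\end{equation}
Put $\ell=\lceil a_v/h\rceil$, and note that $0\le\ell\le32$. The set $N^{\ell h}(v)$ is contained in $N^{a_v}(v)$ and omits fewer than $h$ of its elements. By~\ref{A2}, every $w\in N^{a_v}(v)$ satisfies $r_w(v)\le s(e)+2\le32h$. Hence $N^{\ell h}(v)=R(v,h,\ell)$, and~\ref{B2} gives
\[
|U_j\cap N^{a_v}(v)|\le|U_j\cap R(v,h,\ell)|+h\le\alpha_j\big(d_G(v)-a_v\big)+2h.
\]
The same argument applies to $u$. Adding the two bounds, and using $\alpha_j\ge1/4$ and then~\eqref{eq:h}, we obtain
\[
S\le\alpha_j\big(n-16L-s(e)\big)+4h\le n_j-\frac{16L+s(e)}4+4h\le n_j.\qedhere
\]
\end{proof}

\section{Ordering algorithm}\label{sec:algorithm}

We now define the deletion order and the numbers $r_w(v)$. They depend only on the graph $G$, and not on its parts. Step~1 is the maximum cardinality search of Tarjan and Yannakakis~\cite{TY84}.

\begin{enumerate}[leftmargin=*]
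\item Select the vertices of $G$ one by one, always taking an unselected vertex with as many selected neighbors as possible. Write $u\prec v$ if $u$ is selected before $v$, and let $b(v)$ be the number of neighbors $u$ of $v$ with $u\prec v$.
\item For every vertex $w$, list $N(w)$ in increasing order with respect to $\prec$. Let $r_w(v)\in[d(w)]$ be the position of $v$ in this list.
\item Delete the edges in rounds, with one round for each vertex, following the order $\prec$. In the round of $v$, delete the $b(v)$ edges $uv$ with $u\prec v$, in nonincreasing order of $r_u(v)$.
\end{enumerate}

Ties in Steps~1 and~3 are broken arbitrarily. Every edge is deleted exactly once, namely in the round of its later endpoint. Property~\ref{A1} is immediate from Step~2.

\section{Analysis of the algorithm}\label{sec:analysis}

\subsection{Lower bounding the slack}

The selection rule in Step~1 is used only through the next claim.

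\begin{claim}\label{claim:rank}
If $uv$ is an edge with $u\prec v$, then $r_v(u)\le b(u)+1\le r_u(v)$.
\end{claim}

\begin{proof}
Just before $u$ was selected, it had $b(u)$ selected neighbors, while $v$ was unselected and had $r_v(u)-1$ selected neighbors. The selection rule gives the first inequality. The second holds because all $b(u)$ neighbors of $u$ that precede $u$ also precede $v$.
\end{proof}

\begin{claim}\label{claim:slack}
If $e=uv$ is an edge with $u\prec v$, then $r_u(v)\le s(e)+1$ and $b(v)\le s(e)+1$.
\end{claim}

\begin{proof}
There are $r_u(v)-1$ edges $uv'$ with $v'\prec v$. Both endpoints of such an edge precede $v$, so it is deleted in an earlier round than $e$. This proves the first inequality.

Next, consider the $b(v)$ edges $u'v$ with $u'\prec v$. If one of them is not deleted before $e$, then Claim~\ref{claim:rank} and Step~3 give
\[
r_v(u')\le r_{u'}(v)\le r_u(v).
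\]
By~\ref{A1}, this can happen for at most $r_u(v)$ vertices $u'$. Thus at least $b(v)-r_u(v)$ edges at $v$ are deleted before $e$. Together with the edges at $u$ counted above, this gives
\[
s(e)\ge\big(r_u(v)-1\big)+\big(b(v)-r_u(v)\big)=b(v)-1.\qedhere
\]
\end{proof}

\begin{claim}\label{claim:A2}
Property~\ref{A2} holds.
\end{claim}

\begin{proof}
Let $e=uv$ with $u\prec v$. We check both endpoints, using Claims~\ref{claim:rank} and~\ref{claim:slack}.

Suppose that $uw$ is an edge not deleted before $e$. Then $w=v$ or $v\prec w$, so $u\prec w$. Therefore
\[
r_w(u)\le b(u)+1\le r_u(v)\le s(e)+1.
\]

Now suppose that $vw$ is an edge not deleted before $e$. If $v\prec w$, then $r_w(v)\le b(v)+1\le s(e)+2$. If $w\prec v$, then $wv$ and $e$ are deleted in the same round, and Step~3 gives $r_w(v)\le r_u(v)\le s(e)+1$.
\end{proof}

\subsection{Choosing the partition}

\begin{lemma}\label{lem:partition}
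There is a partition $V(G)=U_1\cup U_2\cup U_3$ satisfying \ref{B1} and \ref{B2}.
\end{lemma}

\begin{proof}
To each vertex $w$ we assign a vector $z_w$ whose coordinates are indexed by the triples $(v,h,\ell)$:
\[
z_w(v,h,\ell)=\begin{cases}144/h&\text{if }w\in R(v,h,\ell),\\0&\text{otherwise.}\end{cases}
\]
Fix $w$ and $h$. If $w\in R(v,h,\ell)$, then $v$ is a neighbor of $w$ with $r_w(v)\le32h$. By~\ref{A1}, there are at most $32h$ such vertices $v$, and there are $33$ values of $\ell$. Hence
\[
\|z_w\|_2^2\le\sum_{h\in\mH}33\cdot32h\cdot\frac{144^2}{h^2}\le\frac{2\cdot33\cdot32\cdot144^2}{L}=\frac{43\,794\,432}{5\cdot10^7}<1.
\]
Lemma~\ref{lem:round} now gives a partition satisfying~\ref{B1}. In the coordinate $(v,h,\ell)$, its conclusion reads
\[
\frac{144}h\,\Big||U_j\cap R(v,h,\ell)|-\alpha_j|R(v,h,\ell)|\Big|\le144,
\]
which implies~\ref{B2}.
\end{proof}

Claim~\ref{claim:A2} and Lemmas~\ref{lem:partition} and~\ref{lem:frame} together prove Theorem~\ref{thm:split}.

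\section{Parts of size one less than a prime}\label{sec:prime}

Here we prove Theorem~\ref{thm:prime}. We work with the graph polynomial, as in the method of Alon and Tarsi~\cite{AT92}, which Fleischner and Stiebitz~\cite{FS92} applied to strong colorings of cycles. Sizes one less than a prime play a similar role in Glynn's theorem on Latin squares~\cite{G10} and in the colored Tverberg theorem of Blagojevi\'c, Matschke, and Ziegler~\cite{BMZ15}. The facts about tensor products of Jordan blocks used below are classical in modular representation theory, and we include their short proofs.

Fix an odd prime $p$. By a \emph{module} we mean a finite-dimensional vector space $M$ over $\F_p$ with a linear map $D\colon M\to M$ such that $D^p=0$. Submodules are $D$-invariant subspaces, and isomorphisms commute with $D$. The tensor product of two modules, taken over $\F_p$, is a module under the rule
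\[
D(f\otimes g)=Df\otimes g+f\otimes Dg.
\]
Here $D^p=0$ because $p$ divides $\binom pi$ for $0<i<p$.

For $0\le a\le p-1$, let $P_a$ be the module of polynomials in one variable of degree at most $a$, where $D$ is differentiation. It is a single Jordan block of size $a+1$. By the Jordan normal form, every module is isomorphic to a direct sum of such blocks, with uniquely determined multiplicities, and the number of blocks is $\dim\ker D$. We identify $\bigotimes_vP_{a_v}$ with the space of polynomials of degree at most $a_v$ in each variable $x_v$. Under this identification, $D=\sum_v\partial/\partial x_v$, so $D(x_u-x_v)=0$.

A module is \emph{free} if all its blocks have size $p$. An element $f$ of a module $M$ is \emph{essential in $M$} if $Df=0$ and $f\notin DM$. In a free module the kernel of $D$ lies in its image. Consequently,
\begin{equation}\label{eq:essential}
\text{an essential element of $M$ does not lie in any free submodule of $M$.}
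\end{equation}
We will show that Ore-degeneracy makes the graph polynomial essential, whereas the absence of a decomposition would place it in a free submodule.

\begin{lemma}\label{lem:tensor}
The following hold.
\begin{enumerate}[(i)]
\item The tensor product of a free module with any module is free.
\item If $N\ge2$ is even, then $P_{p-2}^{\otimes N}$ is isomorphic to the direct sum of $P_0$ and a free module.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to consider $P_{p-1}\otimes M$. If $f=\sum_{i=0}^{p-1}x^i\otimes m_i$ satisfies $Df=0$, then $(i+1)m_{i+1}=-Dm_i$ for $0\le i\le p-2$. Thus $f$ is determined by $m_0$, and $P_{p-1}\otimes M$ has at most $\dim M$ blocks. Their sizes are at most $p$ and add up to $p\dim M$, so they all equal $p$.

(ii) By (i), it suffices to treat $N=2$. Call the variables $x$ and $y$. For $1\le i\le p-2$, the polynomial $D^{p-1}(x^{p-2}y^i)$ is homogeneous of degree $i-1$, and its coefficient of $y^{i-1}$ is $(p-1)!\,i\ne0$. These $p-2$ polynomials are therefore linearly independent. The rank of $D^{p-1}$ is the number of blocks of size $p$, so there are at least $p-2$ such blocks. The total dimension is $(p-1)^2=p(p-2)+1$, which leaves exactly one block of size $1$.
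\end{proof}

For a graph $H$, orient the edges arbitrarily and put $F_H=\prod_{uv\in E(H)}(x_u-x_v)$. The orientation only affects the sign. If $H$ is $(p-1)$-Ore-degenerate, then all its degrees are at most $p-2$, as one sees from the first edge deleted at a given vertex.

\begin{lemma}\label{lem:essential}
If $H$ is $(p-1)$-Ore-degenerate, then $F_H$ is essential in $M_H=\bigotimes_{v\in V(H)}P_{d_H(v)}$.
\end{lemma}

\begin{proof}
We use induction on the number of edges. If there are none, then $F_H=1$ and $DM_H=0$, so the statement holds. Otherwise, let $e=uv$ be the first edge of a deletion order witnessing the hypothesis. Put $a=d_H(u)$ and $b=d_H(v)$. Then $a+b\le p-1$, and $H-e$ is again $(p-1)$-Ore-degenerate.

Consider the following two submodules of $P_a\otimes P_b$, in the variables $x_u$ and $x_v$:
\[
Y=\operatorname{span}\{D^i(x_u^ax_v^b):0\le i\le a+b\},\qquad Z=(x_u-x_v)\cdot(P_{a-1}\otimes P_{b-1}).
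\]
The substitution $x_u=x_v=x$ commutes with $D$ and vanishes on $Z$. It sends the listed generators of $Y$ to $x^{a+b}$ and its successive derivatives, which form a basis of $P_{a+b}$ because $a+b<p$. Hence $\dim Y=a+b+1$ and $Y\cap Z=0$. Since $\dim Z=ab$, we conclude that $P_a\otimes P_b=Y\oplus Z$.

Tensor this decomposition with the factors belonging to the other vertices. It follows that multiplication by $x_u-x_v$ is an isomorphism from $M_{H-e}$ onto a submodule $Z'$ of $M_H$, where $M_H=Y'\oplus Z'$ for another submodule $Y'$. By induction, $F_H=\pm(x_u-x_v)F_{H-e}$ is essential in $Z'$. As $Z'\cap DM_H=DZ'$, it is also essential in $M_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $V=V(G)=V_1\cup\cdots\cup V_k$ and $W=\bigotimes_{v\in V}P_{p-2}$. Number the vertices of $V_i$ as $v_{i,1},\ldots,v_{i,p-1}$, and identify $[p-1]$ with $\F_p\setminus\{0\}$. Let $\Sigma$ be the set of maps $\sigma\colon V\to[p-1]$ that are bijective on every part. Each $\sigma\in\Sigma$ amounts to $k$ permutations of $[p-1]$, and we write $\sgn(\sigma)$ for the product of their signs. Define a linear map $\Omega\colon W\to\F_p$ by
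\[
\Omega(f)=\sum_{\sigma\in\Sigma}\sgn(\sigma)f(\sigma),
\]
where $f(\sigma)$ is the value of $f$ at the point $(\sigma(v))_{v\in V}$.

We claim that $\ker\Omega$ is a free submodule of $W$. The map $\Omega$ is the tensor product of $k$ copies of the map $\omega\colon P_{p-2}^{\otimes(p-1)}\to\F_p$ given by
\[
\omega(f_1\otimes\cdots\otimes f_{p-1})=\det\big(f_a(c)\big)_{a,c\in[p-1]}.
\]
This is an alternating multilinear form in $p-1=\dim P_{p-2}$ arguments. Therefore $\omega\circ D=\tr(D|_{P_{p-2}})\,\omega$, which is zero since $D$ is nilpotent. It follows that $\Omega\circ D=0$, so $\ker\Omega$ is a submodule. Next, consider the product of Vandermonde polynomials
\[
\Phi=\prod_{i\in[k]}\ \prod_{1\le a<b\le p-1}\big(x_{v_{i,b}}-x_{v_{i,a}}\big).
\]
It has degree $p-2$ in each variable, so $\Phi\in W$. Moreover, $D\Phi=0$ and
\[
\Omega(\Phi)=\Big((p-1)!\prod_{1\le a<b\le p-1}(b-a)\Big)^k\ne0.
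\]
Thus $W=\F_p\Phi\oplus\ker\Omega\cong P_0\oplus\ker\Omega$ as modules. Since $|V|=k(p-1)$ is even, Lemma~\ref{lem:tensor}(ii) and the uniqueness of the Jordan form show that $\ker\Omega$ is free, as claimed.

Now form a graph $H$ from $G$ by attaching $p-2-d_G(v)$ new leaves to each $v\in V$. The new leaves are not placed in any part. Each new edge has degree sum $p-1$. Deleting the new edges first and then those of $G$, we see that $H$ is $(p-1)$-Ore-degenerate. By Lemma~\ref{lem:essential}, the polynomial $F_H$ is essential in $M_H=W\otimes Q$, where $Q$ is the module of multilinear polynomials in the variables of the new leaves.

The kernel of $\Omega\otimes\mathrm{id}_Q$ is $(\ker\Omega)\otimes Q$, which is free by Lemma~\ref{lem:tensor}(i). So~\eqref{eq:essential} gives $(\Omega\otimes\mathrm{id}_Q)(F_H)\ne0$. In particular, there is some $\sigma\in\Sigma$ such that substituting $x_v=\sigma(v)$ for all $v\in V$ does not turn $F_H$ into the zero polynomial. As $F_G$ divides $F_H$, we have $F_G(\sigma)\ne0$. Hence $\sigma$ is a proper coloring of $G$ that uses each of the $p-1$ colors once on every part. Its color classes are the required independent transversals.
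\end{proof}

\section{Reducing to three primes}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:vinogradov} with $m=n+3$. We obtain an absolute constant $n_0\ge2$ such that every even $n\ge n_0$ can be written as $n_1+n_2+n_3$, where $n_j\ge n/4$ and $n_j+1$ is an odd prime for each $j\in[3]$.

Suppose first that $n\ge n_0$ is even and $n\ge\theta(G)+8\cdot10^8$. Choose such $n_1,n_2,n_3$, and take the partition $U_1,U_2,U_3$ given by Theorem~\ref{thm:split}. The graph $G[U_j]$ is $n_j$-Ore-degenerate, and its parts $U_j\cap V_1,\ldots,U_j\cap V_k$ have size $n_j$. By Theorem~\ref{thm:prime} with $p=n_j+1$, it decomposes into $n_j$ independent transversals. These are also independent transversals of $G$, and the three families together decompose $V(G)$.

Suppose next that $n>n_0$ is odd and $n\ge\theta(G)+10^9$. Removing one vertex from each part leaves a graph to which the even case applies, since the Ore-degree does not increase. In particular, $G$ has an independent transversal $T$. The even case also applies to $G-T$, and adding $T$ to the resulting decomposition gives a decomposition of $V(G)$.

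Thus the conclusion holds whenever $n>n_0$ and $n\ge\theta(G)+10^9$, and we may take $C=\max\{10^9,n_0+1\}$. The bound on $s\chi(G)$ follows, because neither adding isolated vertices nor discarding the edges inside the parts increases the Ore-degree.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have not proved Conjecture~\ref{con:strong} in its exact form. Theorem~\ref{thm:prime} loses nothing, so the constant $C$ comes entirely from the passage to three primes. This raises the question of whether every $n$-Ore-degenerate multipartite graph with parts of size $n$ can be decomposed into independent transversals, for every $n$. A positive answer would imply the conjecture.

Our proof of Theorem~\ref{thm:prime} shows that a certain signed sum over colorings is nonzero, and gives no efficient way to find a nonzero term. It would be interesting to know whether the decomposition in Theorem~\ref{thm:main} can be found in polynomial time.

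\end{document}
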